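# Existence and uniqueness of extensions of topological field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the problem of extending topological field theories down to points, in every dimension and without a semisimplicity hypothesis. Every Atiyah–Segal theory with values in a symmetric monoidal $\infty$-category $V$ is the top layer of a fully extended theory whose target deloops $V$. Two fully extended theories with equivalent once-extended parts become equivalent after a change of target that preserves $V$. If only their Atiyah–Segal parts agree, the same holds after a fully faithful enlargement of $V$, which cannot be avoided in general. Consequently there is a target in which fully extended theories and Atiyah–Segal theories have the same classification.

The main tool is an excision theorem for symmetric monoidal $(\infty,n)$-categories with duals, which we prove by unfolding.

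## 1 Introduction

Let $X$ and $Y$ be spectra. A map $\tau_{\geq k}X\to Y$ can always be extended over $X$ if we may replace $Y$ by a pushout, and two extensions become homotopic after a second pushout. By the long exact sequence, neither step changes the homotopy groups of $Y$ above degree $k$. Invertible topological field theories are maps of spectra [FH]. So an invertible theory that is given only on manifolds of the top dimensions extends to points in essentially one way.

General field theories are functors of higher categories, and this argument is not available for them. With a prescribed target an extension need not exist: a two-dimensional theory extends to the Morita 2-category of algebras only if its Frobenius algebra is semisimple [SP1]. When extensions exist there may be many [Ste].

Carqueville and Montiel Montoya [CM] therefore ask whether a theory extends for *some* target with the correct top layer. They expect this for two-dimensional theories that come from suitable defect theories, and prove it for Landau–Ginzburg models. Freed, Scheimbauer and Teleman [FST] build a new target for Reshetikhin–Turaev theories. For these theories they confirm the suspicion that all the information needed to reach the point is already present in dimensions one, two and three. The general problem is the following.

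> Does every topological field theory extend to points, and is the extension determined by what the theory does in the top dimensions?

We show that both answers are yes when the target is allowed to grow, and we determine how much it has to grow.

### Main results

Write $\Omega\mathcal C=\mathcal C(\mathbf 1,\mathbf 1)$. Let $n\geq2$, and let $\mathrm{Bord}_n$ be the bordism $(\infty,n)$-category for any tangential structure [Lu, CS]. It has duals [Lu, Example 2.3.23], and $\Omega^k\mathrm{Bord}_n$ is the bordism category whose objects are closed $k$-manifolds.

A *fully extended theory* is a symmetric monoidal functor $F\colon\mathrm{Bord}_n\to\mathcal T$, where $\mathcal T$ is an $(\infty,n)$-category with duals. Its *once-extended part* is $\Omega^{n-2}F$, and its *Atiyah–Segal part* is $\Omega^{n-1}F$. The latter takes values in the $\infty$-category $\Omega^{n-1}\mathcal T$ of state spaces.

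We call a symmetric monoidal functor $u\colon\mathcal T\to\mathcal T'$ of $(\infty,n)$-categories with duals an *enlargement* if $\Omega^{n-1}u$ is fully faithful. It is a *strict* enlargement if $\Omega^{n-1}u$ is an equivalence.

**Theorem A.**

1. *Let $V$ be a rigid symmetric monoidal $\infty$-category. Every theory $\Omega^{n-1}\mathrm{Bord}_n\to V$ is the Atiyah–Segal part of a fully extended theory whose target satisfies $\Omega^{n-1}\mathcal T\simeq V$.*
2. *Let $F_0,F_1\colon\mathrm{Bord}_n\to\mathcal T$ be fully extended theories. Every equivalence of their once-extended parts extends to an equivalence $uF_0\simeq uF_1$, for some strict enlargement $u$.*
3. *Every equivalence of their Atiyah–Segal parts extends to an equivalence $uF_0\simeq uF_1$, for some enlargement $u$.*
4. *The enlargement in (3) cannot always be chosen strict.*

Rigidity of $V$ is no restriction, since a theory lands in the dualizable objects. In (3) there is a universal enlargement, and the only obstruction to strictness is the existence of a fibre functor on its category of state spaces (Theorem 4.2.2).

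The target can be chosen once and for all. By a *tower* we mean a sequence $(\mathcal U_n)_{n\geq1}$ of symmetric monoidal $(\infty,n)$-categories with duals, together with equivalences $\Omega\mathcal U_{n+1}\simeq\mathcal U_n$.

**Theorem B.** *Fix a rigid symmetric monoidal $\infty$-category $V$ and a set of dimensions and tangential structures.*

1. *There is a tower $\mathcal U$ with $\mathcal U_1\simeq V$ such that every Atiyah–Segal theory in $V$ extends to $\mathcal U_n$. Moreover, restriction is a bijection from equivalence classes of fully extended theories in $\mathcal U_n$ to those of once-extended theories in $\mathcal U_2$.*
2. *There is a tower $\overline{\mathcal U}$ with a fully faithful symmetric monoidal functor $V\to\overline{\mathcal U}_1$ such that restriction is a bijection*
$$\pi_0\mathrm{Map}(\mathrm{Bord}_n,\overline{\mathcal U}_n)\xrightarrow{\ \cong\ }\pi_0\mathrm{Map}(\Omega^{n-1}\mathrm{Bord}_n,\overline{\mathcal U}_1).$$
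*If $V$ is an ordinary $\mathbb C$-linear category, then $\overline{\mathcal U}_1$ can be chosen to be one too.*

For example, every theory with values in finite-dimensional super vector spaces has exactly one extension to $\overline{\mathcal U}_n$, up to equivalence. The proofs do not use the cobordism hypothesis. They apply to any $(\infty,n)$-category with duals in place of $\mathrm{Bord}_n$.

### Examples and applications

We prove Theorem A in a relative form. It implies that descent along a change of tangential structure, such as from framings to orientations, can be checked in the top dimensions (Corollary 5.1.1). The example for part (4) is the two-dimensional Euler theory with parameter $-1$. We also remove the extendedness hypothesis from Schommer-Pries's theorem that tori detect invertibility (Corollary 5.3.1).

### Outline of the proof

The uniqueness statements rest on the following substitute for the long exact sequence. Here $\otimes$ denotes the pushout of symmetric monoidal categories.

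**Theorem C.** *Let $\mathcal C\leftarrow\mathcal A\to\mathcal B$ be symmetric monoidal functors of $(\infty,n)$-categories with duals. For $1\leq k\leq n-1$, the canonical functor*
$$\Omega^k\mathcal C\otimes_{\Omega^k\mathcal A}\Omega^k\mathcal B\longrightarrow\Omega^k(\mathcal C\otimes_{\mathcal A}\mathcal B)$$
*is fully faithful.*

The cells of a pushout of higher categories are hard to describe directly. We avoid them by using *unfolding*, which was proposed by Lurie [Lu, §3.3] and established by Haugseng and Nikolaus [HN]. It replaces $\mathcal C$ by $\Omega\mathcal C$ together with a cocartesian fibration of rigid $\infty$-categories, whose fibre over $z$ is the $\infty$-category of morphisms $\mathbf 1\to z$. This fibration is the bottom differential of the categorical chain complex of $\mathcal C$.

The problem is thereby reduced to pushouts of such fibrations. Mapping spaces in a pushout of rigid $\infty$-categories are realizations of comma categories. Duality makes the fibrations bicartesian, so Quillen's Theorem B shows that these mapping spaces can be computed fibrewise. This gives the case $k=1$, and the other cases follow by looping.

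### Related work

The closest results are those of [CM] and [FST] described above. Johnson-Freyd and Reutter have announced an algebraic closure of the tower of higher vector spaces, intended as a universal target in the semisimple setting [JF]. These works give much finer information about their targets than we do. Our targets are produced by universal constructions, and we make no claim that they are explicit, semisimple or Cauchy complete. In exchange, the results cover all theories in all dimensions.

Theorem A(1) is a rather formal consequence of unfolding and may be known to experts, though we know of no reference. Building a target from the bordisms themselves is in the spirit of the universal construction of [BHMV]. The substance of this paper lies in Theorem C and the uniqueness statements.

Unfolding was obtained independently by Heine [He]. The use of Quillen's Theorem B for bicartesian fibrations follows Steimle [St] and [HN, §4.4]. Base change over rigid categories is standard [GR], and related results for presentable higher categories appear in Scholze's lectures on his work with Stefanich [Sch].

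### Organization

Section 2 recalls duals and the two forms of unfolding that we need. Section 3 proves Theorem C. Section 4 applies it to extension problems and constructs the towers. Section 5 specializes to bordism categories.

### Notation

- $\mathrm{SM}_n$ is the $\infty$-category of small symmetric monoidal $(\infty,n)$-categories. A *map* is a strong symmetric monoidal functor, and $0$ is the initial object.
- $\iota_k\mathcal C$ is the underlying $(\infty,k)$-category of $\mathcal C$.
- For an $\infty$-category $C$, we write $|C|$ for its realization and $\mathcal P(C)$ for its presheaves of spaces.

## 2 Background

This section collects the results that we take from the literature. We discuss duals in §2.1 and unfolding in §2.2.

### 2.1 Duals, loops and pushouts

**Definition 2.1.1.** An object of $\mathrm{SM}_n$ *has duals* if its objects are dualizable and its $i$-morphisms have left and right adjoints for $0<i<n$. For $n=1$ we call it *rigid*, and we write $\mathrm{Rig}\subseteq\mathrm{SM}_1$ for the full subcategory of rigid objects.

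We use the following standard facts.

- $\mathrm{SM}_n$ is presentable, and its finite coproducts are products. The inclusion $\mathrm{SM}_n\subseteq\mathrm{SM}_{n+1}$ preserves colimits.
- The inclusion of the categories with duals into $\mathrm{SM}_n$ has a right adjoint [Lu, Claim 2.3.19]. It discards, from the top dimension down, the cells that lack iterated adjoints or duals. Hence *colimits of categories with duals have duals*.
- The functor $\Omega\colon\mathrm{SM}_n\to\mathrm{SM}_{n-1}$ has a fully faithful left adjoint $\mathbf B$, the one-object delooping [HN, §4.2]. For $n\geq2$ both functors preserve the property of having duals.
- $\Omega$ preserves filtered colimits and takes fully faithful maps to equivalences.

**Observation 2.1.2.** A symmetric monoidal subcategory of $\mathcal C\otimes_{\mathcal A}\mathcal B$ that contains the images of $\mathcal C$ and $\mathcal B$ is the whole pushout, because its inclusion has a section. In particular, every object has the form $c\otimes b$ with $c\in\mathcal C$ and $b\in\mathcal B$.

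**Observation 2.1.3.** Let $p\colon E\to Z$ be a map in $\mathrm{Rig}$. The equivalences $E(e\otimes x,y)\simeq E(x,e^\vee\otimes y)$ are compatible with $p$, so $p$-cocartesian morphisms are closed under tensor products. Dualization exchanges $p$-cocartesian and $p$-cartesian morphisms.

Thus if $p$ is a cocartesian fibration, it is also a cartesian fibration. Likewise, a square of maps between two such fibrations that preserves cocartesian morphisms also preserves cartesian ones. Finally, the fibre $E_{\mathbf 1}$ is rigid.

### 2.2 Unfolding

**Definition 2.2.1.** Let $\mathrm{Pin}_n\subseteq\mathrm{Fun}([1],\mathrm{SM}_n)$ be the full subcategory of essentially surjective maps $Z\to\mathcal C$ with $Z\in\mathrm{Rig}$.

**Theorem 2.2.2** ([HN, §§2.3–2.4]). *Sending $Z\to\mathcal C$ to $(Z,\mathcal C(\mathbf 1,-)|_Z)$ is an equivalence from $\mathrm{Pin}_n$ to the following $\infty$-category. Its objects are pairs $(Z,H)$, with $Z\in\mathrm{Rig}$ and $H\colon Z\to\mathrm{Cat}_{(\infty,n-1)}$ lax symmetric monoidal. A morphism $(Z,H)\to(Z',H')$ is a map $j\colon Z\to Z'$ together with a monoidal transformation $H\to j^*H'$.*

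**Observation 2.2.3.** We note three consequences.

(a) By Observation 2.1.2, $\mathrm{Pin}_n$ is closed under pushouts in $\mathrm{Fun}([1],\mathrm{SM}_n)$.

(b) Lax symmetric monoidal functors are commutative algebras for Day convolution, and left Kan extension $j_!$ is symmetric monoidal. So $\mathrm{Pin}_n\to\mathrm{Rig}$ is a cocartesian fibration, with transport $j_!$.

(c) If $j$ is fully faithful, then so is the map $\mathcal C\to\mathcal C'$ underlying a cocartesian lift of $j$. Indeed, $\mathcal C(x,y)\simeq H(x^\vee\otimes y)$, and $H\to j^*j_!H$ is an equivalence.

A *monoidal fibration* is a map $E\to Z$ in $\mathrm{SM}_1$ that is a cocartesian fibration and whose cocartesian morphisms are closed under tensor products. Morphisms of monoidal fibrations are squares of maps that preserve cocartesian morphisms. Straightening identifies monoidal fibrations over $Z$ with lax symmetric monoidal functors $Z\to\mathrm{Cat}_\infty$ [HN, §2.2].

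**Definition 2.2.4.** Let $\mathrm{Fib}$ be the $\infty$-category of monoidal fibrations $E\to Z$ with $E$ and $Z$ rigid.

An object of $\mathrm{SM}_n$ is *left 2-rigid* if its objects are dualizable and every 1-morphism out of $\mathbf 1$ has a left adjoint. For $n\geq2$, let $\mathrm{Pin}^2_n\subseteq\mathrm{Fun}([2],\mathrm{SM}_n)$ be the full subcategory of sequences $Z\to\mathcal D\to\mathcal C$ such that

- $Z$ is rigid, and $\mathcal D\in\mathrm{SM}_2$ and $\mathcal C$ are left 2-rigid;
- the first map is essentially surjective on objects, and the second on objects and 1-morphisms.

**Theorem 2.2.5** ([HN, §3.1 and §3.3]).

1. *Let $(Z\to\mathcal D)\in\mathrm{Pin}_2$, and let $E\to Z$ be the monoidal fibration for $\mathcal D(\mathbf 1,-)|_Z$. Then $E$ is rigid if and only if $\mathcal D$ is left 2-rigid.*
2. *Sending $Z\to\mathcal D\to\mathcal C$ to the pair $(\Omega\mathcal D\to\Omega\mathcal C,\ E\to Z)$ is an equivalence*
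$$\mathrm{Pin}^2_n\simeq\mathrm{Pin}_{n-1}\times_{\mathrm{Rig}}\mathrm{Fib},$$
*where $\mathrm{Fib}\to\mathrm{Rig}$ takes the fibre over $\mathbf 1$.*

The forgetful functor from $\mathrm{Pin}^2_n$ to left 2-rigid categories has the right adjoint $\mathcal C\mapsto(\iota_1\mathcal C\to\iota_2\mathcal C\to\mathcal C)$. We write
$$p_{\mathcal C}\colon E_{\mathcal C}\to Z_{\mathcal C}=\iota_1\mathcal C$$
for the resulting object of $\mathrm{Fib}$. Its fibre over $\mathbf 1$ is $V_{\mathcal C}=\iota_1\Omega\mathcal C$.

## 3 Excision for categories with duals

In this section we prove Theorem C. We compute mapping spaces in pushouts of rigid $\infty$-categories in §3.1 and construct pushouts in $\mathrm{Fib}$ in §3.2. In §3.3 we return to $(\infty,n)$-categories by means of Theorem 2.2.5.

### 3.1 Mapping spaces in pushouts

For functors $C\xleftarrow{g}A\xrightarrow{f}B$ and objects $c\in C$ and $b\in B$, put
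$$(c\downarrow A\downarrow b)=C_{c/}\times_CA\times_BB_{/b}.$$
Its objects are triples $(a,\ c\to ga,\ fa\to b)$.

**Lemma 3.1.1.** *Suppose that $f$ and $g$ are maps in $\mathrm{Rig}$, with pushout $D$.*

1. *The adjunction $f_!\dashv f^*$ on presheaves is an adjunction of $\mathcal P(A)$-modules in $\mathrm{Pr}^L$.*
2. *Composition in $D$ gives an equivalence $|c\downarrow A\downarrow b|\simeq D(c,b)$.*

*Proof.* The functor $f^*$ preserves colimits. The projection map $X\otimes f^*Y\to f^*(f_!X\otimes Y)$ is an equivalence when $X$ is dualizable, in particular when $X$ is representable. Both sides preserve colimits in $X$, so it is always an equivalence. This proves (1).

The universal property of Day convolution gives $\mathcal P(D)\simeq\mathcal P(C)\otimes_{\mathcal P(A)}\mathcal P(B)$. Let $f'\colon C\to D$ and $g'\colon B\to D$ be the structure maps. By (1), the adjunction $f'_!\dashv f'^*$ is the base change of $f_!\dashv f^*$. Hence the Beck–Chevalley map $g_!f^*\to f'^*g'_!$ is an equivalence. Apply it to the presheaf represented by $b$ and evaluate at $c$. The result is
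$$\operatorname*{colim}_{(a,\ c\to ga)}B(fa,b)\simeq D(c,b),$$
and the left side is $|c\downarrow A\downarrow b|$. ∎

**Notation 3.1.2.** For the rest of this section, fix maps $\mathcal C\xleftarrow{g}\mathcal A\xrightarrow{f}\mathcal B$ of $(\infty,n)$-categories with duals, where $n\geq2$. We also write $g$ and $f$ for the induced maps. Form the pushouts
$$E=E_{\mathcal C}\otimes_{E_{\mathcal A}}E_{\mathcal B},\qquad Z=Z_{\mathcal C}\otimes_{Z_{\mathcal A}}Z_{\mathcal B},\qquad V=V_{\mathcal C}\otimes_{V_{\mathcal A}}V_{\mathcal B}$$
in $\mathrm{Rig}$, and let $p\colon E\to Z$ be the induced map.

The map $p$ need not be a cocartesian fibration. The next proposition shows that it nevertheless retains the structure coming from $\mathcal B$ and $\mathcal C$.

**Proposition 3.1.3.**

1. *The map $V\to E_{\mathbf 1}$ is fully faithful.*
2. *The maps $E_{\mathcal C}\to E$ and $E_{\mathcal B}\to E$ take cocartesian morphisms to $p$-cocartesian morphisms.*

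Both parts follow from a description of the fibres of $p$ on mapping spaces. For $c\in E_{\mathcal C}$ and $b\in E_{\mathcal B}$, consider the functor
$$q\colon J=(c\downarrow E_{\mathcal A}\downarrow b)\longrightarrow I=(pc\downarrow Z_{\mathcal A}\downarrow pb).$$
By Lemma 3.1.1, its realization is the map $E(c,b)\to Z(pc,pb)$.

**Lemma 3.1.4.** *Let $t=(z,\ \gamma\colon pc\to gz,\ \beta\colon fz\to pb)$ be an object of $I$. Then the fibre of $E(c,b)\to Z(pc,pb)$ over the image of $t$ is the realization of*
$$J_t\simeq\bigl(\gamma_!c\downarrow(E_{\mathcal A})_z\downarrow\beta^*b\bigr).$$
*Here the comma category is formed using the functors $(E_{\mathcal C})_{gz}\leftarrow(E_{\mathcal A})_z\to(E_{\mathcal B})_{fz}$ on fibres.*

*Proof.* By Observation 2.1.3, the functors $p_{\mathcal A}$, $p_{\mathcal B}$ and $p_{\mathcal C}$ are bicartesian fibrations, and $f$ and $g$ preserve both cartesian and cocartesian morphisms. The induced functors
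$$(E_{\mathcal C})_{c/}\to(Z_{\mathcal C})_{pc/},\qquad(E_{\mathcal B})_{/b}\to(Z_{\mathcal B})_{/pb}$$
are also bicartesian. Their cartesian and cocartesian morphisms are detected in $E_{\mathcal C}$ and $E_{\mathcal B}$, respectively [HTT, 2.4.3.1, 2.4.3.2, and their duals].

So $q$ is a fibre product of bicartesian fibrations along squares that preserve both kinds of morphisms, and is therefore bicartesian. Its transport functors have adjoints, and hence induce equivalences on realizations. By Quillen's Theorem B, the fibre of $|J|\to|I|$ over $t$ is $|J_t|$; see [St, Theorem 2.3].

An object of $J_t$ consists of an object $a\in(E_{\mathcal A})_z$, a morphism $c\to ga$ over $\gamma$, and a morphism $fa\to b$ over $\beta$. The universal properties of $c\to\gamma_!c$ and $\beta^*b\to b$ give the stated description. ∎

*Proof of Proposition 3.1.3.* (1) Every object of $V$ is a tensor product of objects of $V_{\mathcal C}$ and $V_{\mathcal B}$. By duality it therefore suffices to show that $V(c,b)\to E_{\mathbf 1}(c,b)$ is an equivalence for $c\in V_{\mathcal C}$ and $b\in V_{\mathcal B}$.

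The target is the fibre of $E(c,b)\to Z(\mathbf 1,\mathbf 1)$ over the identity, which is the image of $t=(\mathbf 1,\mathrm{id},\mathrm{id})$. By Lemma 3.1.4 this fibre is $|c\downarrow V_{\mathcal A}\downarrow b|$. By Lemma 3.1.1 the same realization computes $V(c,b)$. Both identifications are given by composition, so they are compatible with the map in question.

(2) By symmetry it is enough to treat a cocartesian morphism $w\colon c\to c'$ of $E_{\mathcal C}$. We must show that
$$\begin{array}{ccc}E(c',y)&\longrightarrow&E(c,y)\\ \downarrow&&\downarrow\\ Z(pc',py)&\longrightarrow&Z(pc,py)\end{array}$$
is a pullback for each $y\in E$. Write $y=c_0\otimes b$. By duality we may replace $w$ by the cocartesian morphism $c_0^\vee\otimes w$ and $y$ by $b$.

Every point of $Z(pc',pb)$ is then the image of a triple $(z,\gamma',\beta)$, and it maps to the image of $(z,\gamma'\circ pw,\beta)$. By Lemma 3.1.4, the map on vertical fibres is the realization of the functor
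$$\bigl(\gamma'_!c'\downarrow(E_{\mathcal A})_z\downarrow\beta^*b\bigr)\longrightarrow\bigl((\gamma'\circ pw)_!c\downarrow(E_{\mathcal A})_z\downarrow\beta^*b\bigr)$$
given by precomposition with $(\gamma'\circ pw)_!c\to\gamma'_!c'$. This morphism is invertible because $w$ is cocartesian. ∎

### 3.2 Pushouts of fibrations

We now turn $p$ into a fibration without changing the mapping spaces in its fibres.

**Construction 3.2.1.** Let $S\subseteq E$ be the smallest symmetric monoidal subcategory that contains all equivalences and the images of the cocartesian morphisms of $E_{\mathcal B}$ and $E_{\mathcal C}$. By Proposition 3.1.3(2) and Observation 2.1.3, all morphisms in $S$ are $p$-cocartesian.

The free cocartesian fibration on $p$ is $E\times_Z\mathrm{Fun}([1],Z)\to Z$ [GHN, Theorem 4.5]. Its fibre over $z$ is the $\infty$-category $E_{/z}$ of pairs $(e,\ \alpha\colon pe\to z)$, and transport is composition with $\alpha$. Forming free fibrations preserves products. Hence this is a monoidal fibration, and it is also free as such.

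Let $S_z$ consist of the morphisms of $E_{/z}$ whose image in $E$ lies in $S$. These classes are preserved by transport and by tensor products. Localization of $\infty$-categories preserves finite products [HA, §4.1.7], so
$$z\longmapsto E_{/z}[S_z^{-1}]$$
is a lax symmetric monoidal functor. Let $p^+\colon E^+\to Z$ be the corresponding monoidal fibration. It receives a map $E\to E^+$ over $Z$, given by $e\mapsto(e,\mathrm{id})$. Put $V^+=E^+_{\mathbf 1}$.

**Proposition 3.2.2.** *The fibration $p^+$ is the pushout of $p_{\mathcal C}\leftarrow p_{\mathcal A}\to p_{\mathcal B}$ in $\mathrm{Fib}$. The induced map $j\colon V\to V^+$ is fully faithful.*

*Proof.* We first show that $p^+$ is the pushout among all monoidal fibrations. Let $p'\colon E'\to Z'$ be a monoidal fibration. A square of maps $(\varphi,\psi)\colon p\to p'$ extends uniquely to a morphism out of the free fibration, by the formula
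$$(e,\alpha)\longmapsto\psi(\alpha)_!\,\varphi(e).$$
A morphism $w\colon e\to e'$ in $S$ gives a morphism $(e,pw)\to(e',\mathrm{id})$ in $S_{pe'}$, and every morphism in every $S_z$ is a transport of one of these. The extension inverts this morphism exactly when $\varphi(w)$ is cocartesian.

So morphisms $p^+\to p'$ are the same as squares $p\to p'$ that take $S$ to cocartesian morphisms. The cocartesian morphisms of $E'$ form a symmetric monoidal subcategory. The condition therefore says that the restrictions to $p_{\mathcal B}$ and $p_{\mathcal C}$ are morphisms of monoidal fibrations. Since $E$ and $Z$ are pushouts, this is the required universal property.

Next we show that $E^+$ is rigid. By Theorem 2.2.2, $p^+$ corresponds to an object $Z\to\mathcal D$ of $\mathrm{Pin}_2$, which receives maps from $Z_{\mathcal B}\to\iota_2\mathcal B$ and $Z_{\mathcal C}\to\iota_2\mathcal C$. A 1-morphism $\mathbf 1\to z$ of $\mathcal D$ is an object of $E^+_z$. It is thus represented by a pair $(e,\alpha)$, and is the composite
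$$\mathbf 1\xrightarrow{\ e\ }pe\xrightarrow{\ \alpha\ }z.$$
By Observation 2.1.2, $e$ is a tensor product of 1-morphisms coming from $\mathcal B$ and $\mathcal C$, so it has a left adjoint. The morphisms of $Z$ that acquire a left adjoint in $\mathcal D$ form a symmetric monoidal subcategory. It contains the images of $Z_{\mathcal B}$ and $Z_{\mathcal C}$, because $\mathcal B$ and $\mathcal C$ have duals. By Observation 2.1.2 it is all of $Z$, so $\alpha$ also has a left adjoint.

Hence $\mathcal D$ is left 2-rigid, and $E^+$ is rigid by Theorem 2.2.5(1). This proves the first assertion.

Finally, $j$ is the composite
$$V\longrightarrow E_{\mathbf 1}\longrightarrow E_{/\mathbf 1}\longrightarrow E_{/\mathbf 1}[S_{\mathbf 1}^{-1}].$$
The first functor is fully faithful by Proposition 3.1.3(1), and the second is the inclusion of a full subcategory. For $e\in E_{\mathbf 1}$, the space of morphisms $(x,\alpha)\to(e,\mathrm{id})$ in $E_{/\mathbf 1}$ is the fibre of $E(x,e)\to Z(px,\mathbf 1)$ over $\alpha$. As a functor of $(x,\alpha)$ it inverts $S_{\mathbf 1}$, because the morphisms of $S$ are $p$-cocartesian.

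So $(e,\mathrm{id})$ is $S_{\mathbf 1}$-local. Localization does not change mapping spaces into a local object, and therefore $j$ is fully faithful. ∎

### 3.3 The excision theorem

*Proof of Theorem C.* Suppose first that $k=1$, and put $\mathcal W=\Omega\mathcal C\otimes_{\Omega\mathcal A}\Omega\mathcal B$. By Observation 2.2.3(a), the object $\omega=(V\to\mathcal W)$ is the pushout in $\mathrm{Pin}_{n-1}$ of the objects $V_{\mathcal X}\to\Omega\mathcal X$, for $\mathcal X=\mathcal C,\mathcal A,\mathcal B$. Let
$$\omega\longrightarrow\omega^+=(V^+\to\mathcal W^+)$$
be the cocartesian lift of $j$. By Proposition 3.2.2 and Observation 2.2.3(c), the map $\mathcal W\to\mathcal W^+$ is fully faithful.

The pair $(\omega^+,p^+)$ is an object of $\mathrm{Pin}_{n-1}\times_{\mathrm{Rig}}\mathrm{Fib}$, and it receives a cocone from the unfoldings of $\mathcal C$, $\mathcal A$ and $\mathcal B$. We claim that this cocone is a pushout. Let $(\omega',p')$ be another object, lying over $V'\in\mathrm{Rig}$. Since $\omega\to\omega^+$ is cocartesian,
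$$\begin{aligned}\mathrm{Map}\bigl((\omega^+,p^+),(\omega',p')\bigr)&\simeq\mathrm{Map}(\omega^+,\omega')\times_{\mathrm{Map}(V^+,V')}\mathrm{Map}(p^+,p')\\&\simeq\mathrm{Map}(\omega,\omega')\times_{\mathrm{Map}(V,V')}\mathrm{Map}(p^+,p').\end{aligned}$$
Each of $\omega$, $V$ and $p^+$ is the pushout of the corresponding data for $\mathcal C$, $\mathcal A$ and $\mathcal B$. Commuting the two fibre products proves the claim.

By Theorem 2.2.5(2), we obtain a pushout in $\mathrm{Pin}^2_n$ whose last term $\mathcal Q$ satisfies $\Omega\mathcal Q\simeq\mathcal W^+$. Passing to the last term is a left adjoint. So $\mathcal Q$ is the pushout of $\mathcal C\leftarrow\mathcal A\to\mathcal B$ among left 2-rigid categories.

The pushout $\mathcal C\otimes_{\mathcal A}\mathcal B$ in $\mathrm{SM}_n$ has duals, and in particular is left 2-rigid. It therefore agrees with $\mathcal Q$. This identifies the map in the theorem with $\mathcal W\to\mathcal W^+$, and proves the case $k=1$.

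For $k>1$, factor the map as
$$\Omega^k\mathcal C\otimes_{\Omega^k\mathcal A}\Omega^k\mathcal B\longrightarrow\Omega\bigl(\Omega^{k-1}\mathcal C\otimes_{\Omega^{k-1}\mathcal A}\Omega^{k-1}\mathcal B\bigr)\longrightarrow\Omega^k(\mathcal C\otimes_{\mathcal A}\mathcal B).$$
The first map is fully faithful by the case $k=1$, applied to $(\infty,n-k+1)$-categories with duals. By induction the second is $\Omega$ of a fully faithful map, and so is an equivalence. ∎

**Warning 3.3.1.** The map in Theorem C is usually not essentially surjective. For the span $0\leftarrow\mathbb Z\to0$ and $k=1$, it is $0\to\mathbb Z$.

## 4 Extension problems

We now apply excision. In §4.1 we show that the top layers of a category with duals can be replaced freely. In §4.2 we solve a relative extension problem, and in §4.3 we iterate the solution to construct towers.

### 4.1 Changing the top layers

**Proposition 4.1.1.** *Let $\mathcal C\in\mathrm{SM}_n$ have duals, let $0\leq k\leq n-1$, and let $\Omega^k\mathcal C\to\mathcal Y$ be a map in $\mathrm{SM}_{n-k}$. Put*
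$$\mathcal C[\mathcal Y]=\mathcal C\otimes_{\mathbf B^k\Omega^k\mathcal C}\mathbf B^k\mathcal Y.$$
*Then $\mathcal Y\to\Omega^k(\mathcal C[\mathcal Y])$ is an equivalence. If $\mathcal Y$ has duals, then so does $\mathcal C[\mathcal Y]$.*

*Proof.* The last assertion holds because colimits of categories with duals have duals. The case $k=0$ is trivial.

Suppose that $k=1$. Write $\mathcal X=\Omega\mathcal C$, $Z=\iota_1\mathcal C$ and $H=\mathcal C(\mathbf 1,-)|_Z$, and let $e\colon0\to Z$ be the unit. Under Theorem 2.2.2, the object $0\to\mathbf B\mathcal X$ corresponds to $(0,\mathcal X)$. By Observation 2.2.3(a), $Z\to\mathcal C[\mathcal Y]$ is the pushout of
$$(Z,H)\longleftarrow(0,\mathcal X)\longrightarrow(0,\mathcal Y).$$
By Observation 2.2.3(b), this pushout is $(Z,\ H\otimes_{e_!\mathcal X}e_!\mathcal Y)$, with the relative tensor product formed for Day convolution.

Convolution with $e_!\mathcal X$ is the objectwise product with $\mathcal X$, and likewise for $\mathcal Y$. Evaluation at $\mathbf 1$ preserves colimits. Evaluating the bar construction therefore gives
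$$\Omega(\mathcal C[\mathcal Y])\simeq H(\mathbf 1)\otimes_{\mathcal X}\mathcal Y\simeq\mathcal Y.$$

For $k>1$, put $\mathcal Y'=(\Omega\mathcal C)[\mathcal Y]$. Since $\mathbf B$ preserves pushouts, we have $\mathcal C[\mathcal Y]\simeq\mathcal C\otimes_{\mathbf B\Omega\mathcal C}\mathbf B\mathcal Y'$. The case $k=1$ gives $\Omega(\mathcal C[\mathcal Y])\simeq\mathcal Y'$, and induction gives $\Omega^{k-1}\mathcal Y'\simeq\mathcal Y$. ∎

### 4.2 The relative extension theorem

**Definition 4.2.1.** Let $0\leq k\leq n-1$. An *extension problem of level $k$* consists of

- maps $f\colon\mathcal A\to\mathcal B$ and $F\colon\mathcal A\to\mathcal T$ of $(\infty,n)$-categories with duals;
- a map $G\colon\Omega^k\mathcal B\to\Omega^k\mathcal T$ with an equivalence $G\circ\Omega^kf\simeq\Omega^kF$.

A *solution over* $u\colon\mathcal T\to\mathcal T'$ is a map $\mathcal B\to\mathcal T'$ under $\mathcal A$, together with an identification of its $k$-fold looping with $\Omega^ku\circ G$ under $\Omega^k\mathcal A$.

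**Theorem 4.2.2.** *Every extension problem of level $k$ has an initial solution, over a map $u\colon\mathcal T\to\mathcal T^\sharp$. It has the following properties.*

1. *$\mathcal T^\sharp$ has duals and $\Omega^ku$ is fully faithful. Thus $u$ is an enlargement, and it is strict if $k\leq n-2$.*
2. *If $\mathcal A=0$, then $\Omega^ku$ is an equivalence.*
3. *There is a solution over some map that is an equivalence on $\Omega^k$ if and only if $\Omega^ku$ has a symmetric monoidal retraction.*

*Proof.* Put $\mathcal A'=\mathcal A[\Omega^k\mathcal B]$. By the adjunction $\mathbf B^k\dashv\Omega^k$, the pair $(F,G)$ with its given equivalence amounts to a map $F'\colon\mathcal A'\to\mathcal T$. Similarly, $(f,\mathrm{id})$ defines $f'\colon\mathcal A'\to\mathcal B$. A solution over $u$ is precisely an extension of $uF'$ along $f'$. The initial solution is therefore
$$\mathcal T^\sharp=\mathcal T\otimes_{\mathcal A'}\mathcal B,$$
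and this has duals.

By Proposition 4.1.1, $\Omega^kf'$ is an equivalence. For $k=0$ this gives $\mathcal T^\sharp\simeq\mathcal T$. For $k\geq1$, Theorem C shows that
$$\Omega^k\mathcal T\simeq\Omega^k\mathcal T\otimes_{\Omega^k\mathcal A'}\Omega^k\mathcal B\longrightarrow\Omega^k\mathcal T^\sharp$$
is fully faithful. Then $\Omega^{k+1}u$ is an equivalence, and (1) follows.

If $\mathcal A=0$, comparing universal properties gives $\mathcal T^\sharp\simeq(\mathcal T\times\mathcal B)[\Omega^k\mathcal T]$. The right side is formed using the map $\mathrm{id}\otimes G\colon\Omega^k\mathcal T\times\Omega^k\mathcal B\to\Omega^k\mathcal T$. So (2) follows from Proposition 4.1.1.

For (3), a retraction $\Omega^k\mathcal T^\sharp\to\Omega^k\mathcal T$ gives a solution over $\mathcal T\to\mathcal T^\sharp[\Omega^k\mathcal T]$. This map is an equivalence on $\Omega^k$ by Proposition 4.1.1. Conversely, a solution over $\mathcal T\to\mathcal T'$ gives a map $\mathcal T^\sharp\to\mathcal T'$ under $\mathcal T$. If $\Omega^k\mathcal T\to\Omega^k\mathcal T'$ is an equivalence, looping this map yields a retraction. ∎

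**Corollary 4.2.3.** *Let $F_0,F_1\colon\mathcal C\to\mathcal T$ be maps of $(\infty,n)$-categories with duals, and let $0\leq k\leq n-1$. Every equivalence $\Omega^kF_0\simeq\Omega^kF_1$ extends to an equivalence $uF_0\simeq uF_1$ for some enlargement $u$. If $k\leq n-2$, then $u$ can be chosen strict.*

*Proof.* Let $\mathcal A$ be the coproduct $\mathcal C\times\mathcal C$, and let $f\colon\mathcal A\to\mathcal C$ be the fold map. Let $F$ have components $F_0$ and $F_1$, and put $G=\Omega^kF_0$. The given equivalence makes this an extension problem of level $k$. A solution identifies both $uF_0$ and $uF_1$ with a single map out of $\mathcal C$, compatibly with the given equivalence. Now apply Theorem 4.2.2(1). ∎

### 4.3 One target for all theories

**Observation 4.3.1.** Let $\mathcal U$ be a tower, and let $\mathcal U_n\to\mathcal T$ be a map to an $(\infty,n)$-category with duals. This extends to a map of towers $\mathcal U\to\mathcal U'$ with $\mathcal U'_n=\mathcal T$. Indeed, put $\mathcal U'_m=\Omega^{n-m}\mathcal T$ for $m\leq n$, and $\mathcal U'_{m+1}=\mathcal U_{m+1}[\mathcal U'_m]$ for $m\geq n$. This is a tower by Proposition 4.1.1.

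Filtered colimits of towers exist and are computed levelwise, since $\Omega$ preserves them.

The next lemma lets us keep the state spaces linear. By a *linear category* we mean an ordinary $\mathbb C$-linear symmetric monoidal category with bilinear tensor product.

**Lemma 4.3.2.** *Let $i\colon V\to W$ be a fully faithful map in $\mathrm{Rig}$, with $V$ a linear category. Then there is a map $W\to W'$ to a rigid linear category such that $V\to W'$ is linear and fully faithful.*

*Proof.* Let $M$ be the category of linear functors from $V^{\mathrm{op}}$ to all complex vector spaces, with Day convolution. The linear Yoneda embedding extends to a map $\mathcal P(V)\to M$ of commutative algebras in $\mathrm{Pr}^L$. Put $M'=M\otimes_{\mathcal P(V)}\mathcal P(W)$. This is an algebra over the ordinary category of vector spaces, so it is a linear category.

By Lemma 3.1.1(1), $i_!\dashv i^*$ is an adjunction of $\mathcal P(V)$-modules, and its unit is invertible. The same is then true of its base change, so $M\to M'$ is fully faithful. Let $W'$ be the full subcategory of dualizable objects of $M'$, which is essentially small. The map $W\to M'$ lands in $W'$, and its restriction to $V$ is the composite $V\to M\to M'$. ∎

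**Theorem 4.3.3.** *Let $V\in\mathrm{Rig}$, and let $\mathcal S$ be a set of pairs $(n,\mathcal C)$ with $\mathcal C\in\mathrm{SM}_n$ having duals. For a tower $\mathcal U$, a pair $(n,\mathcal C)\in\mathcal S$ and $0\leq k\leq n-1$, consider the restriction*
$$r_k\colon\pi_0\mathrm{Map}(\mathcal C,\mathcal U_n)\longrightarrow\pi_0\mathrm{Map}(\Omega^k\mathcal C,\mathcal U_{n-k}).$$

1. *There is a tower with $\mathcal U_1\simeq V$ for which every $r_k$ is surjective, and bijective if $k\leq n-2$.*
2. *There is a tower with a fully faithful map $V\to\mathcal U_1$ for which every $r_k$ is bijective. If $V$ is linear, then $\mathcal U_1$ and this map can be chosen linear.*

*Proof.* An *existence problem* for a tower $\mathcal U$ is an element of the target of some $r_k$. A *uniqueness problem* is a pair of elements with the same image under some $r_k$. In case (1) we consider uniqueness problems only for $k\leq n-2$. A map of towers $\mathcal U\to\mathcal U'$ *solves* a problem if the element acquires a preimage, or if the two elements become equal.

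Call a map of towers *admissible* if on level 1 it is an equivalence in case (1), and fully faithful in case (2). In the linear version of (2) we also require level 1 to be a linear functor of linear categories. Admissible maps are closed under transfinite composition.

Every problem is solved by an admissible map. For existence problems use Theorem 4.2.2(2), and for uniqueness problems use Corollary 4.2.3. In both cases Observation 4.3.1 extends the resulting map on level $n$ to a map of towers. In the linear version, follow it by the map of towers obtained from Lemma 4.3.2 and Observation 4.3.1.

The problems for a given tower form a set, and a solved problem stays solved under further maps. By well-ordering the problems and composing transfinitely, we get one admissible map $\mathcal U\to R(\mathcal U)$ that solves them all.

Choose a regular cardinal $\kappa$ such that all the $\Omega^k\mathcal C$ are $\kappa$-compact. Let $\mathcal U^0=(\mathbf B^{n-1}V)_{n\geq1}$ and $\mathcal U^{\alpha+1}=R(\mathcal U^\alpha)$, and take colimits at limit ordinals. Put $\mathcal U=\mathcal U^\kappa$. By compactness, each $r_k$ for $\mathcal U$ is the filtered colimit of the corresponding maps for the $\mathcal U^\alpha$ with $\alpha<\kappa$. Every problem for $\mathcal U$ thus arises at some stage $\alpha<\kappa$, and is solved at stage $\alpha+1$. ∎

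## 5 Examples and applications

We finish by specializing to field theories. We deduce the main theorems in §5.1, give the counterexample for Theorem A(4) in §5.2, and discuss invertibility in §5.3.

### 5.1 Bordism categories

*Proof of Theorem A(1)–(3) and Theorem B.* For Theorem A(1), apply Proposition 4.1.1 with $k=n-1$ and take $\mathcal T=\mathrm{Bord}_n[V]$. Parts (2) and (3) are Corollary 4.2.3 for $\mathcal C=\mathrm{Bord}_n$, with $k=n-2$ and $k=n-1$ respectively. Theorem B is Theorem 4.3.3 for the given set of bordism categories. ∎

For $n=2$ and an ordinary category $V$, we may pass to the homotopy bicategory of $\mathcal T$. So every two-dimensional theory can be extended to the point in the sense of [CM], whether or not it is known to come from a defect theory.

**Corollary 5.1.1.** *Let $\theta\to\theta'$ be a map of tangential structures, and let $F\colon\mathrm{Bord}^\theta_n\to\mathcal T$ be a fully extended theory. Every factorization of its Atiyah–Segal part through $\theta'$-bordisms extends to a factorization of $uF$ through $\mathrm{Bord}^{\theta'}_n$, for some enlargement $u$. For a factorization of the once-extended part, $u$ can be chosen strict.*

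*Proof.* Apply Theorem 4.2.2 to $f\colon\mathrm{Bord}^\theta_n\to\mathrm{Bord}^{\theta'}_n$. ∎

### 5.2 The Euler theory

The following example proves Theorem A(4). Ambiguities of this kind for invertible theories are familiar; compare [Ste] and [FST]. Let $\mathrm{Vec}$ be the category of finite-dimensional complex vector spaces.

**Proposition 5.2.1.** *There is an oriented theory $F\colon\mathrm{Bord}_2\to\mathbf B\mathrm{Vec}$ whose Atiyah–Segal part is trivial, but which remains nontrivial after every strict enlargement.*

*Proof.* The groupoid completion of the oriented bordism 2-category is the connective spectrum $X=\Sigma^2MTSO(2)$ [SP3]. The Picard spectrum of $\mathbf B\mathrm{Vec}$ is $\Sigma^2H\mathbb C^\times$. Let $U\colon X\to H\mathbb Z$ be the Thom class, and let $F$ be the invertible theory given by
$$X\xrightarrow{\ U\ }H\mathbb Z\xrightarrow{\ \mathrm{Sq}^2\ }\Sigma^2H\mathbb Z/2\longrightarrow\Sigma^2H\mathbb C^\times.$$
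It factors through the discrete monoid $\mathbb Z$, so $\Omega F$ is trivial. Since $\mathrm{Sq}^2U=w_2U$, its class corresponds under the Thom isomorphism to the nontrivial element $-1$ of $H^2(BSO(2);\mathbb C^\times)\cong\mathbb C^\times$.

Let $\mathbf B\mathrm{Vec}\to\mathcal T'$ be a strict enlargement, and let $P$ be the Picard spectrum of $\mathcal T'$. Then $\tau_{\geq1}P\simeq\Sigma^2H\mathbb C^\times$, so the fibre of $\Sigma^2H\mathbb C^\times\to P$ is $\Sigma^{-1}H\pi_0P$. There are no nonzero maps from the connective spectrum $X$ to this fibre. Hence $[X,\Sigma^2H\mathbb C^\times]\to[X,P]$ is injective, and $F$ remains nontrivial in $\mathcal T'$. ∎

### 5.3 Invertibility

Schommer-Pries [SP2] proved that an oriented once-extended theory of dimension $n\geq2$, with values in any symmetric monoidal $(\infty,2)$-category, is invertible as soon as its value on the torus $T^{n-1}$ is invertible. This answered a question of Jian for once-extended theories. The extendedness hypothesis can now be dropped, for every target.

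**Corollary 5.3.1.** *An oriented Atiyah–Segal theory of dimension $n\geq2$, with values in any symmetric monoidal $\infty$-category, is invertible if and only if its value on $T^{n-1}$ is invertible.*

*Proof.* Replace the target by its subcategory of dualizable objects. By Theorem A(1), the theory is the Atiyah–Segal part of a fully extended theory $F$. If the value on the torus is invertible, then $\Omega^{n-2}F$ is invertible by [SP2], and hence so is $\Omega^{n-1}F$. The converse is immediate. ∎
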